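\documentclass[a4paper, 10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\title[Smoothness of ind-groups and normality questions]
{On the smoothness of ind-groups acting on varieties and related normality questions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{maincor}[mainthm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exa}{Example}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\name}[1]{\textsc{#1\/}}
\renewcommand{\AA}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
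\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sH}{\mathsf H}
\newcommand{\ov}{\overline}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
	We prove that, in characteristic zero, a connected ind-group acting
	faithfully on a variety has a filtration by smooth varieties if and only if
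	it has a filtration by algebraic subgroups. In all other cases it has no
	smooth charts, not even analytic or formal ones. This determines the
	irreducible affine varieties whose automorphism group is a union of smooth
	varieties. It also contains the non-smoothness of polynomial loop groups,
	due to \name{Fishel}, \name{Grojnowski} and \name{Teleman}, and that of
	$\Aut(\AA^2)$, due to \name{Furter} and \name{Kraft}. The main tool is a
	bound for the number of weights of a vector field at its zeros. Finally, we
	show that for $n \geq 2$ the group $\Aut(\AA^n)$ has no filtration by
	normal, or even seminormal, varieties.
\end{abstract}

\maketitle

\setcounter{subsection}{-1}

\subsection{Introduction}
The ground field $k$ is algebraically closed of characteristic zero.

An ind-group in the sense of \name{Shafarevich} \cite{Sh66, Sh81} is a group
$G = \varinjlim G_n$, exhausted by closed embeddings
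$G_1 \hookrightarrow G_2 \hookrightarrow \ldots$ of varieties, whose operations
are morphisms. The main examples are the automorphism groups $\Aut(X)$ of affine
varieties and the groups $H(\OO(X))$ of maps from $X$ to a linear algebraic group
$H$. \name{Shafarevich} wanted to study them through their Lie algebras, as one
does for algebraic groups. His starting point was that ind-groups are smooth in
an infinitesimal sense (see \cite{Sh81} and \S4.3 of \cite{Ku02}).

To carry arguments over from finite dimension, one usually needs more: the
members of some filtration have to be well behaved. For instance,
\name{Stampfli} \cite{St12} separates the topologies of \name{Shafarevich} and
\name{Kambayashi} on an affine ind-variety when the members of a filtration are
normal or Cohen-Macaulay at a point where their dimension is unbounded.
\name{Furter} and \name{Kraft} \cite{FK18} prove that a bijective homomorphism of
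connected ind-groups is an isomorphism if the target is \emph{strongly smooth},
i.e., locally filtered by smooth connected varieties. A property of an
ind-variety need not be visible in any filtration, as \cite{St12} illustrates for
irreducibility. So one has to ask which ind-groups have smooth filtrations.

The obvious ones are the \emph{nested} ind-groups, i.e., those filtered by
algebraic subgroups. In the other direction, two kinds of examples are known.
\name{Fishel}, \name{Grojnowski} and \name{Teleman} \cite{FGT08} computed the
Hodge cohomology of the loop Grassmannian of a simple group $H$ and deduced that
$H(\CC[t])$ is not a complex Lie group (see also Proposition~4.1 in \cite{Te03}).
\name{Furter} and \name{Kraft} showed that $\Aut(\AA^2)$ is not strongly smooth,
by comparing it with the automorphism group of the free associative algebra in
two variables. Both arguments depend on special features of the group. Our main
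result answers the question for all connected ind-groups of transformations.

\begin{mainthm}
	\label{A.thm}
	Let $G$ be a connected ind-group that acts faithfully on a variety. Then the
	following statements are equivalent:
	\begin{itemize}
		\item[i)] $G$ is nested.
		\item[ii)] $G$ has a filtration by smooth varieties.
		\item[iii)] $G$ has a filtration by varieties that are smooth at the
		neutral element $e$.
		\item[iv)] $G$ is ind-regular at $e$.
	\end{itemize}
\end{mainthm}

Condition iv) only asks that each $G_n$ map to some $G_m$ through a smooth formal
germ (see Definition~\ref{reg.def}). Over $\CC$ it holds whenever $G$ is
analytically locally isomorphic to a vector space. Thus a connected ind-group of
transformations is a complex manifold only if it is a union of finite-dimensional
groups.

\name{Perepechko} \cite{Pe26}, building on \cite{PR23}, recently proved that for
an irreducible affine variety $X$ the neutral component $\Aut^\circ(X)$ is nested
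if and only if the $\mathbb G_a$-subgroups of $\Aut(X)$ commute with each other.
Together with Theorem~\ref{A.thm} this gives

\begin{maincor}
	\label{B.cor}
	Let $X$ be an irreducible affine variety. Then $\Aut^\circ(X)$ has a
	filtration by smooth varieties if and only if any two $\mathbb G_a$-actions on
	$X$ commute.
\end{maincor}

In particular, this fails for $\Aut(\AA^n)$ for all $n \geq 2$.
Theorem~\ref{A.thm} also excludes smooth filtrations of $H(\OO(X))$ whenever $H$
is connected and not solvable and $\dim X > 0$ (see Example~\ref{current.exa}).

After fixing notation in Section~\ref{def.sec}, we prove in
Section~\ref{weights.sec} the following statement. It is the only place in the
proof of Theorem~\ref{A.thm} where ind-regularity is used directly.

\begin{mainprop}
	\label{C.prop}
	Let $G$ be an ind-group that is ind-regular at $e$, and let $E$ be an
	equivariant vector bundle on a smooth $G$-variety $Y$. Then there is a number
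	$N$ with the following property. For every $a \in T_eG$, the endomorphisms
	induced by $a$ on the fibers of $E$ over the zeros of $a$ have altogether at
	most $N$ distinct eigenvalues.
\end{mainprop}

For projective $Y$, this belongs to the localization theory of \name{Bott}
\cite{Bo67} and of \name{Carrell} and \name{Lieberman} \cite{CL73}. Here the
action need not extend to any compactification of $Y$, and smoothness of $G$ takes
the place of such an extension. The bound $N$ is a sum of logarithmic Hodge
numbers (see Proposition~\ref{weights.prop}). The idea that Hodge theory obstructs
smoothness of an ind-variety comes from \cite{FGT08}. We apply Hodge theory to the
variety acted on, and compute no cohomology of $G$.

In Section~\ref{lie.sec} we deduce that the Lie algebra of vector fields induced
by $G$ is an iterated extension of abelian and finite-dimensional Lie algebras. In
Section~\ref{nested.sec} we conclude that $G$ is nested. The last section concerns
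normality. It shows that the normality hypothesis of \cite{St12} holds for no
filtration of \name{Shafarevich}'s principal example.

\begin{mainthm}
	\label{D.thm}
	Let $n \geq 2$. In every filtration of $\Aut(\AA^n)$, only finitely many
	members are seminormal at the identity.
\end{mainthm}

\subsection{Definitions and notation}
\label{def.sec}
A \emph{variety} is a reduced separated $k$-scheme of finite type, and points are
closed points. For ind-varieties we follow \cite{FK18}; they need not be affine.
A \emph{filtration} is any filtration equivalent to the given one. For an
ind-group $G = \varinjlim G_n$ we assume $e \in G_1$, and we put
$T_eG = \varinjlim T_eG_n$. A connected ind-group has a filtration by irreducible
varieties (\S1.6 and \S2.2 in \cite{FK18}).

\begin{defn}
	\label{reg.def}
	The ind-group $G$ is \emph{ind-regular at $e$} if for every $n$ there exists
	$m \geq n$ such that the restriction map of completed local rings is a
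	composite of local $k$-algebra homomorphisms
	\[
		\widehat{\OO}_{G_m, e} \longrightarrow k[[t_1, \ldots, t_r]]
		\longrightarrow \widehat{\OO}_{G_n, e}
	\]
	for some $r$.
\end{defn}

This does not depend on the filtration. As algebraic groups are smooth, the
implications i) $\Rightarrow$ ii) $\Rightarrow$ iii) $\Rightarrow$ iv) of
Theorem~\ref{A.thm} are clear.

A \emph{$G$-variety} is a variety $X$ with an action such that $G \times X \to X$
is a morphism. Let $X$ be a smooth $G$-variety. Every $a \in T_eG$ induces a
vector field $\xi_a$ on $X$, and we put
\[
	\fg_X := \{ \, \xi_a \mid a \in T_eG \, \} \, .
\]
The group $G$ acts on $\fg_X$ by $g_* \xi_a = \xi_{\Ad(g) a}$. This action is
\emph{regular}: for $\xi \in \fg_X$ and a morphism $\varphi \colon Z \to G$ from a
variety, $z \mapsto \varphi(z)_* \xi$ is a morphism to a finite-dimensional
subspace of $\fg_X$ (Lemma~2.1 in \cite{PZ26}). The derivative of
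$g \mapsto g_* \xi$ at $e$ in the direction $a$ is $-[\xi_a, \xi]$. Hence $\fg_X$
is a Lie algebra, and its $G$-stable subspaces are ideals.

A \emph{zero} of $a$ is a point $x$ with $\xi_a(x) = 0$. If $E$ is an equivariant
vector bundle on $X$, then $a$ acts on the fiber $E_x$ over a zero $x$ by an
endomorphism $a_x$. If $E$ is a line bundle, we call $a_x \in k$ the \emph{weight}
of $a$ at $x$.

A \emph{good pair} $(\ov W, D)$ is a smooth variety with a simple normal crossing
divisor. We write $\Omega^*(\log D)$ for the sheaf of graded algebras of
logarithmic forms. The de Rham differential plays no role for this sheaf.

\subsection{Weights at the zeros of a vector field}
\label{weights.sec}

Let $Y$ be a smooth variety. Choose a good pair $(\ov Y, D)$ with $\ov Y$ complete
and $Y = \ov Y \setminus D$, and put
\[
	\sH^{p,q} := H^q(\ov Y, \Omega^p(\log D)) \, , \qquad
	\sH := \bigoplus_{p,q} \sH^{p,q} \, , \qquad
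	N(Y) := \sum_q \dim \sH^{q,q} \, .
\]

\begin{prop}
	\label{weights.prop}
	Let $G$ be ind-regular at $e$, let $Y$ be a smooth $G$-variety and let $L$ be
	an equivariant line bundle on $Y$. Then every $a \in T_eG$ has at most $N(Y)$
	distinct weights at its zeros.
\end{prop}

\begin{rem}
	This implies Proposition~\ref{C.prop} with $N = N(\PP(E))$, where $\PP(E)$ is
	the bundle of lines in $E$. Indeed, an eigenline of $a_y$ is a zero of $a$ in
	$\PP(E)$, and the eigenvalue is the weight on the tautological line bundle.
\end{rem}

The proof needs three lemmata. Fix $M \geq 1$. By a \emph{semi-simplicial object}
$S_\bullet$ we mean objects $S_0, \ldots, S_M$ with face maps
$d_0, \ldots, d_n \colon S_n \to S_{n-1}$ such that $d_i d_j = d_{j-1} d_i$ for
$i < j$. In the nerve $G^\bullet$ of $G$, the maps $d_0$ and $d_n$ omit the first
and the last entry of $(g_1, \ldots, g_n)$, and the other $d_i$ multiply $g_i$ and
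$g_{i+1}$. We denote by $k^\bullet$ the nerve of the additive group.

\begin{lem}
	\label{nerve.lem}
	Let $G$ be ind-regular at $e$ and let $a \in T_eG$. Then there exist a
	semi-simplicial pointed variety $(B_\bullet, b_\bullet)$ with all $B_n$
	smooth, affine and irreducible and $B_0$ a point, a semi-simplicial morphism
	$\beta \colon B_\bullet \to G^\bullet$ with $\beta(b_n) = (e, \ldots, e)$, and
	a semi-simplicial linear map $\iota \colon k^\bullet \to T_{b_\bullet}
	B_\bullet$ such that
	\[
		d\beta \, \iota(s_1, \ldots, s_n) = (s_1 a, \ldots, s_n a) \, .
	\]
\end{lem}

\begin{proof}
	We first work with \emph{germs}, i.e., henselizations of pointed varieties.
	Let $G_j^h$ be the germ of $G_j$ at $e$. For given $j$, choose $j' \geq j$ as
	in Definition~\ref{reg.def}, and let $\Spec A$ be a neighbourhood of $e$ in
	$G_{j'}$. By \name{Popescu}'s theorem \cite{Po86}, $k[[t_1, \ldots, t_r]]$ is
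	a filtered colimit of smooth $k$-algebras. So $A \to \widehat{\OO}_{G_j, e}$
	factors through a smooth $k$-algebra $C$. By \name{Artin}'s approximation
	theorem \cite{Ar69} there is an $A$-algebra homomorphism
	$C \to \OO^h_{G_j, e}$. Thus the inclusion of germs factors as
	\[
		G_j^h \xrightarrow{\ \alpha_j \ } S_j \xrightarrow{\ \beta_j \ } G_{j'}^h
	\]
	with a smooth germ $S_j$.

	Choose $j_M \leq \ldots \leq j_0$ such that $a \in T_eG_{j_M}$ and
	$G_{j'_n} \cdot G_{j'_n} \subseteq G_{j_{n-1}}$. On the germs $(S_{j_n})^n$
	define face maps by
	\[
		(\alpha_{j_{n-1}})^{n-1} \circ d_i \circ (\beta_{j_n})^n \, .
	\]
	As $\beta_j \alpha_j$ is the inclusion, these maps satisfy the required
	identities, and the $(\beta_{j_n})^n$ form a morphism to $G^\bullet$. Put
	$\iota(s_1, \ldots, s_n) = (s_i \, d\alpha_{j_n}(a))_i$. This commutes with
	the faces, since the differential of the multiplication at $(e,e)$ is the
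	addition.

	Finally, for $n = 0, 1, \ldots, M$ in turn, represent $(S_{j_n})^n$ by a
	smooth irreducible affine pointed variety $B_n$ on which the maps to $G^n$ and
	to $B_{n-1}$ are defined. The identities hold on $B_n$ because they hold on
	its germ.
\end{proof}

The next lemma is the birational invariance of logarithmic forms; see
Theorem~31.1 in \cite{MP19}.

\begin{lem}
	\label{log.lem}
	Let $(\ov W{}', D')$ and $(\ov W, D)$ be good pairs and let
	$f \colon \ov W{}' \to \ov W$ be a proper morphism that is an isomorphism over
	$\ov W \setminus D$, with $f^{-1}(D) = D'$ as sets. Then
	$\Omega^p(\log D) \to Rf_* \Omega^p(\log D')$ is an isomorphism for all $p$.
\end{lem}

Let $\Lambda_n = \bigoplus_p \Lambda_n^p$ be the algebra of alternating forms on
$k^n$, generated by $ds_1, \ldots, ds_n$. With the differential
$\partial = \sum_i (-1)^i d_i^*$ we get complexes $\Lambda_\bullet^p$. We endow
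$\Lambda_\bullet$ with the Alexander-Whitney product and put
$u := ds_1 \in \Lambda_1^1$.

\begin{lem}
	\label{lambda.lem}
	Let $n < M$. Then $H^n(\Lambda^p_\bullet) = 0$ for $p \neq n$, and
	$H^n(\Lambda^n_\bullet)$ is one-dimensional with basis
	$u^n = ds_1 \wedge \ldots \wedge ds_n$.
\end{lem}

\begin{proof}
	In degrees $< M$ we may use the full simplicial nerve, and hence the
	normalized complex. In degree $n$ it consists of the forms on $k^n$ whose
	restriction to every coordinate hyperplane vanishes. These are the multiples
	of $ds_1 \wedge \ldots \wedge ds_n$.
\end{proof}

Here is the plan for Proposition~\ref{weights.prop}. We compactify the Borel
construction of $Y$ over $B_\bullet$, using a different compactification in each
degree. By Lemma~\ref{log.lem}, logarithmic cohomology does not notice the
difference. This yields an equivariant cohomology of $Y$ whose part of type
$(p,p)$ has dimension at most $N(Y)$. So the Chern class of $L$ satisfies an
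equation of degree at most $N(Y)$, and the weights are roots of it.

\begin{proof}[Proof of Proposition~\ref{weights.prop}]
	Put $N := N(Y)$ and $M := N+1$, and apply Lemma~\ref{nerve.lem}. For
	$b \in B_n$ write $\beta(b) = (g_1(b), \ldots, g_n(b))$.

	\smallskip
	\emph{Step 1. Compactification.}
	The varieties $W_n := B_n \times Y$ form a semi-simplicial variety with
	\[
		d_i(b, y) = (d_i b, y) \quad \textrm{for $i < n$} \, , \qquad
		d_n(b, y) = (d_n b, g_n(b) y) \, .
	\]
	By the same formulas, the $B_n \times L$ form a line bundle on $W_\bullet$.

	We construct good pairs $(\ov W_n, D_n)$ with $W_n = \ov W_n \setminus D_n$
	and proper morphisms $f_n \colon \ov W_n \to B_n \times \ov Y$ extending the
	identity of $W_n$, such that all face maps extend. Put $\ov W_0 = \ov Y$.
	Given $\ov W_{n-1}$, take the closure of the graph of $(d_0, \ldots, d_n)$ in
	$(B_n \times \ov Y) \times (\ov W_{n-1})^{n+1}$. It is proper over
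	$B_n \times \ov Y$, because $\ov W_{n-1}$ is proper over $B_{n-1}$ and each
	face of $W_n$ lies over a morphism $B_n \to B_{n-1}$. Let $\ov W_n$ be a log
	resolution of this closure that is an isomorphism over $W_n$. The identities
	between the faces persist by density.

	Since $d_i(W_n) \subseteq W_{n-1}$, the sheaves $\Omega^*(\log D_n)$ form a
	sheaf of graded algebras $\Omega^*_{\log}$ on $\ov W_\bullet$ (cf.
	\cite{De74}). Let $C_n$ be the complex of global sections of the Godement
	resolution of $\Omega^*(\log D_n)$. It is a complex of modules over
	$R_n := \Gamma(B_n, \Omega^*)$, and it carries an additional grading by the
	degree of forms. The total complex $\Tot C_\bullet$ computes
	$H^*(\ov W_\bullet, \Omega^*_{\log})$. We say that a class has \emph{type}
	$(p,q)$ if it has form degree $p$ and total cohomological degree $q$.

	\smallskip
	\emph{Step 2. The cohomology of $C_n$.}
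	As $B_n$ is smooth and affine, Lemma~\ref{log.lem} and the K\"unneth formula
	show that $f_n^*$ is an isomorphism of $R_n$-modules
	\begin{equation}
		\label{free.eq}
		R_n \otimes \sH \simeq H^*(C_n) \, .
	\end{equation}
	Let $\varepsilon_n \colon R_n \otimes \sH \to \sH$ be induced by the pull-back
	$R_n \to k$ to the point $b_n$. We claim that
	\begin{equation}
		\label{aug.eq}
		\varepsilon_n \circ d_i^* = \varepsilon_{n-1} \quad \textrm{for all $i$} \, .
	\end{equation}
	Choose a good compactification $\ov Y{}'$ of $Y$ such that all the maps
	$y \mapsto (b_n, y)$ extend to morphisms $\tau_n \colon \ov Y{}' \to \ov W_n$.
	By Lemma~\ref{log.lem}, $\tau_0^*$ is bijective on logarithmic cohomology.
	From $f_n \tau_n = (b_n, \tau_0)$ we get
	$\varepsilon_n = (\tau_0^*)^{-1} \tau_n^*$. Since $g_n(b_n) = e$, we have
	$d_i \tau_n = \tau_{n-1}$, and (\ref{aug.eq}) follows.

	\smallskip
	\emph{Step 3. Restriction to the direction $a$.}
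	Evaluating forms at $b_n$ and pulling them back by $\iota$ gives ring
	homomorphisms $R_n \to \Lambda_n$ that commute with the $d_i^*$. Let
	\[
		C'_n := \bigoplus_{j \geq 0}
		\Lambda_n \otimes R_n^{\otimes j} \otimes C_n \, [j]
	\]
	be the bar complex that computes $\Lambda_n \otimes^{\mathbf L}_{R_n} C_n$. It
	is functorial, so we get a complex $\Tot C'_\bullet$ and a morphism
	$\Tot C_\bullet \to \Tot C'_\bullet$. We claim that
	\begin{equation}
		\label{bound.eq}
		\textrm{the classes of type $(N,N)$ of $\Tot C'_\bullet$
		form a space of dimension $\leq N$.}
	\end{equation}
	By (\ref{free.eq}), $H^*(C_n)$ is free over $R_n$. Hence
	$H^q(C'_n) = \Lambda_n \otimes \sH^{*,q}$, and these spaces form the first
	page of the spectral sequence of the finite filtration by $n$. Filter this
	page by the subcomplexes $\Lambda_\bullet^{\geq j} \otimes \sH^{*,q}$. The
	maps $d_i^*$ are semilinear over $d_i^* \colon \Lambda_{n-1} \to \Lambda_n$.
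	By (\ref{aug.eq}) they send $1 \otimes \eta$ to $1 \otimes \eta$ modulo
	$\Lambda_n^{\geq 1} \otimes \sH$. So the graded pieces are the complexes
	$\Lambda^j_\bullet \otimes \sH^{*,q}$ with differential $\partial \otimes 1$.

	The terms that contribute to type $(N,N)$ are therefore
	$H^n(\Lambda_\bullet^j) \otimes \sH^{N-j, N-n}$ with $0 \leq n \leq N < M$. By
	Lemma~\ref{lambda.lem}, their dimensions add up to
	$\sum_n \dim \sH^{N-n,N-n} \leq N$. This proves (\ref{bound.eq}).

	Multiplication by $u$ is defined on $\Tot C'_\bullet$ by
	$u x := ds_1 \cdot d_0^* x \in C'_{n+1}$ for $x \in C'_n$, $n < M$, and by
	$ux := 0$ for $n = M$. It anticommutes with the total differential. So it acts
	on the cohomology, where it raises the type by $(1,1)$.

	\smallskip
	\emph{Step 4. The Chern class.}
	Let $j \colon W_\bullet \to \ov W_\bullet$ be the inclusion. As $\ov W_n$ is
	smooth, $B_n \times L$ extends to a line bundle on $\ov W_n$. So the direct
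	images of the sheaves of nowhere vanishing sections of the $B_n \times L$ form
	a torsor under $j_* \OO^*$ on $\ov W_\bullet$. Applying
	$d \log \colon j_* \OO^* \to \Omega^1_{\log}$ we get a class
	$c \in H^1(\ov W_\bullet, \Omega^1_{\log})$. We denote the images of its cup
	powers in the cohomology of $\Tot C'_\bullet$ again by $c^i$. By
	(\ref{bound.eq}) there are $\gamma_0, \ldots, \gamma_N \in k$, not all zero,
	with
	\begin{equation}
		\label{rel.eq}
		\sum_{i=0}^N \gamma_i \, u^{N-i} c^i = 0 \, .
	\end{equation}

	\smallskip
	\emph{Step 5. Evaluation at a zero.}
	Let $y \in Y$ be a zero of $a$. The points $(b_n, y) \in W_n$ are compatible
	with the faces. Because $\xi_a(y) = 0$, the same holds for the linear maps
	\[
		(\iota, 0) \colon k^n \to T_{b_n} B_n \oplus T_y Y \, .
	\]
	Pulling back forms along them defines a morphism of semi-simplicial ringed
	spaces $(\mathrm{pt}, \Lambda_\bullet) \to (\ov W_\bullet, \Omega^*_{\log})$.
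	It induces $R_n$-linear maps $C_n \to \Lambda_n$ and a ring homomorphism
	$\mathrm{ev}_y \colon H^*(\ov W_\bullet, \Omega^*_{\log}) \to
	H^*(\Lambda_\bullet)$. The maps $C_n \to \Lambda_n$ extend naturally to
	$\Lambda_n$-linear maps $C'_n \to \Lambda_n$. So $\mathrm{ev}_y$ factors
	through a map $H^*(\Tot C'_\bullet) \to H^*(\Lambda_\bullet)$ that commutes
	with $u$.

	Let $\sigma$ be a generator of $L$ near $y$. Near $(b_1, y) \in W_1$ we have
	$g_1(b) \sigma(y') = h(b,y') \, \sigma(g_1(b) y')$ for a unit $h$. Up to sign,
	$\mathrm{ev}_y(c)$ is the pull-back of $d \log h$ by $(\iota, 0)$, which is
	$a_y \, u$. Applying $\mathrm{ev}_y$ to (\ref{rel.eq}) and using $u^N \neq 0$,
	we get
	\[
		\sum_{i=0}^N \pm \gamma_i \, a_y^i = 0 \, ,
	\]
	with signs that do not depend on $y$. Thus all weights of $a$ are roots of one
	non-zero polynomial of degree at most $N$.
\end{proof}

For the affine space, this already decides the question.

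\begin{exa}
	Every vector field of divergence zero is tangent to $\Aut(\AA^n)$ (see
	\cite{FK18}). Let $n \geq 2$ and consider
	$p(x_1) \partial_1 - p'(x_1) x_2 \partial_2$. If $p(t) = 0$, this field
	vanishes at $(t, 0, \ldots, 0)$, and $p'(t)$ is an eigenvalue on the tangent
	space. The number of distinct values $p'(t)$ can be arbitrarily large. By
	Proposition~\ref{C.prop}, $\Aut(\AA^n)$ is not ind-regular at $e$.
\end{exa}

\subsection{The Lie algebra of an ind-regular group}
\label{lie.sec}

In this section $G$ is a connected ind-group that is ind-regular at $e$.

\begin{prop}
	\label{chain.prop}
	For every smooth $G$-variety $X$ there is a chain of $G$-stable ideals
	\begin{equation}
		\label{chain.eq}
		\fg_X = \fa_0 \supseteq \fa_1 \supseteq \ldots \supseteq \fa_s = 0
	\end{equation}
	such that each $\fa_i / \fa_{i+1}$ is abelian or finite-dimensional.
\end{prop}

We use Proposition~\ref{C.prop} twice. Applied to the tangent bundle, it produces
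an invariant fibration along whose fibers $\fg_X$ is finite-dimensional. Applied
to a bundle of Lie algebras on the base, it shows that their Killing form is
constant.

\begin{lem}
	\label{rank.lem}
	Let $X$ be a smooth irreducible $G$-variety of positive dimension and let
	$F = k(X)$. Then there is a $G$-stable subfield $k \subseteq K \subsetneq F$,
	algebraically closed in $F$, such that the $K$-span of $\fg_X$ in $\Der_k F$
	has finite dimension over $K$.
\end{lem}

\begin{proof}
	Put $T := \Der_k F$. Let $\cA$ be the space of $k$-linear maps
	$\delta \colon T \to T$ for which there is $\sigma(\delta) \in T$ with
	\[
		\delta(f v) = f \delta(v) + \sigma(\delta)(f) \, v
		\quad \textrm{for all $f \in F$, $v \in T$} \, .
	\]
	This is a finite-dimensional $F$-vector space. It is the generic fiber of a
	vector bundle $\cA_X$, which is an extension of $T_X$ by $\End(T_X)$. A vector
	field $\xi$ gives the section $\ad \xi$ of $\cA_X$, with
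	$\sigma(\ad \xi) = \xi$. The value of $\ad \xi_a$ at $x$ lies in $\End(T_xX)$
	if and only if $x$ is a zero of $a$, and then it equals $-a_x$.

	Consider the $F$-subspaces $\cD \subseteq \cA$ for which
	$\{ \xi \in \fg_X \mid \ad \xi \in \cD \}$ has finite codimension in $\fg_X$.
	This family is closed under finite intersections, so it has a smallest member
	$\cD$. Put $\fh := \{ \xi \in \fg_X \mid \ad \xi \in \cD \}$. By minimality,
	\begin{equation}
		\label{span.eq}
		\textrm{$\ad \fh'$ spans $\cD$ over $F$ for every subspace
		$\fh' \subseteq \fh$ of finite codimension.}
	\end{equation}
	By uniqueness, $\cD$ and $\fh$ are $G$-stable. In particular $\fh$ is a Lie
	algebra, so the $F$-span $\cD$ of $\ad \fh$ is closed under commutators. Hence
	$\fl := \cD \cap \End_F(T)$ is a $G$-stable Lie subalgebra of $\End_F(T)$
	over $F$.

	We claim that all elements of $\fl$ are nilpotent. Suppose that
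	$\delta \in \fl$ is not. Choose a dense open $U \subseteq X$ over which $\cD$
	defines a subbundle of $\cA_X$ and $\delta$ is a regular section that is
	nowhere nilpotent. There are distinct points $x_1, x_2, \ldots \in U$ such
	that the evaluation map $\fh \to \bigoplus_{i \leq m} \cD(x_i)$ is surjective
	for every $m$. Indeed, once $x_1, \ldots, x_m$ are chosen, the kernel of this
	map has finite codimension. By (\ref{span.eq}) it maps onto $\cD(x)$ for
	general $x$, and we take such a point as $x_{m+1}$.

	Thus for every $m$ there is $a \in T_eG$ with zeros $x_1, \ldots, x_m$ such
	that $a_{x_i}$ is any prescribed multiple of $\delta(x_i)$. We can arrange
	that $a_{x_i}$ has the eigenvalue $i$. For large $m$ this contradicts
	Proposition~\ref{C.prop} for the bundle $T_X$. The claim follows.

	By \name{Engel}'s theorem, $T_0 := \{ v \in T \mid \fl v = 0 \}$ is non-zero.
	The field
	\[
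		K := \{ \, f \in F \mid v(f) = 0 \ \textrm{for all $v \in T_0$} \, \}
	\]
	is $G$-stable, algebraically closed in $F$ and different from $F$. Let
	$\xi_1, \ldots, \xi_r \in \fh$ be a basis of the $F$-span of $\fh$ in $T$, and
	let $\xi = \sum_i f_i \xi_i$ be any element of $\fh$. Then
	$\sum_i f_i \ad \xi_i - \ad \xi$ lies in $\fl$. Applying it to $v \in T_0$
	gives
	\[
		0 = \sum_i f_i [\xi_i, v] - \Big[ \sum_i f_i \xi_i, v \Big]
		= \sum_i v(f_i) \, \xi_i \, .
	\]
	So all $f_i$ lie in $K$. As $\fh$ has finite codimension in $\fg_X$, the lemma
	follows.
\end{proof}

Proposition~\ref{C.prop} is a statement about regular actions. So we need a model
of $K$ on which $G$ acts regularly.

\begin{lem}
	\label{quot.lem}
	Let $X$ be a smooth irreducible $G$-variety and let $K \supseteq k$ be a
	$G$-stable subfield of $F = k(X)$ that is algebraically closed in $F$. After
	replacing $X$ by a $G$-stable dense open subset, there are a smooth
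	irreducible $G$-variety $Y$ and a smooth surjective equivariant morphism
	$\pi \colon X \to Y$ with irreducible fibers such that $k(Y) = K$.
\end{lem}

\begin{proof}
	Let $r$ be the transcendence degree of $F$ over $K$, and let
	$\cF \subseteq T_X$ be the sheaf of vector fields that annihilate $K$. Passing
	to a $G$-stable open subset, we may assume that $\cF$ is a subbundle of rank
	$r$. Call a closed subscheme of $X$ \emph{invariant} if its ideal is stable
	under $\cF$. In characteristic zero, invariance passes to intersections, to
	reduced irreducible components and to singular loci of subvarieties. A
	non-empty invariant subscheme has dimension at least $r$. Hence invariant
	irreducible subvarieties of dimension $r$ are smooth and pairwise disjoint.

	The ring $F \otimes_K F$ is a domain. Let $R \subseteq X \times X$ be the
	closure of the image of its spectrum. This irreducible variety is symmetric,
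	$G$-stable, and contains the diagonal. For a local section $v$ of $\cF$, the
	map $1 \otimes v$ is a derivation of $F \otimes_K F$. So the fibers
	$R_x \subseteq X$ of the first projection $p \colon R \to X$ are invariant.
	The generic fiber of $p$ is geometrically integral of dimension $r$. Thus the
	general fiber is integral of dimension $r$, and hence smooth.

	Consider the set of all $x$ such that $R_x$ is irreducible of dimension $r$
	and $p$ is smooth along $R_x$. It is constructible and $G$-stable, and by
	generic flatness it is dense. Let $U$ be its interior. For $x, x' \in U$ we
	have $x' \in R_x$ if and only if $R_x = R_{x'}$. Therefore
	$R_U := R \cap (U \times U)$ is a closed equivalence relation with smooth
	projections and irreducible classes.

	The quotient $U / R_U$ is a smooth separated algebraic space of finite type,
	and $U \to U/R_U$ is smooth and surjective with the classes as fibers
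	(Tag~04S6 in \cite{Stacks}). Its function field is
	$\{ f \in F \mid f \otimes 1 = 1 \otimes f \} = K$. The quotient commutes with
	products by the varieties $G_n$, so the action of $G$ descends. The largest
	open subscheme $Y$ of $U/R_U$ is dense (Tag~06NH in \cite{Stacks}) and stable
	under all automorphisms. We replace $X$ by the preimage of $Y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{chain.prop}]
	As $G$ is connected, it preserves the components $X_i$ of $X$, and $\fg_X$ is
	a $G$-stable subalgebra of $\bigoplus_i \fg_{X_i}$. So we may assume that $X$
	is irreducible. We use induction on $\dim X$, the case of a point being
	trivial.

	Take $K$ from Lemma~\ref{rank.lem} and $\pi \colon X \to Y$ from
	Lemma~\ref{quot.lem}; shrinking $X$ does not change $\fg_X$. Since
	$\dim Y < \dim X$, the proposition holds for $\fg_Y$. It remains to find a
	chain for the kernel $\fn$ of the surjection $\fg_X \to \fg_Y$. The elements
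	of $\fn$ annihilate $K$. So their $K$-span $\fe$ is a Lie algebra over $K$,
	and it has finite dimension $\rho$ by Lemma~\ref{rank.lem}. Let
	$\kappa \colon \fe \times \fe \to K$ be its Killing form. We claim that
	\begin{equation}
		\label{killing.eq}
		\kappa(\fn, \fn) \subseteq k \, .
	\end{equation}

	For $y \in Y$ let $E_y$ be the Lie algebra of restrictions of elements of
	$\fn$ to the fiber $X_y$. Elements $\xi_1, \ldots, \xi_j \in \fn$ are linearly
	independent in $E_y$ if and only if their tuples of values at some $j$ points
	of $X_y$ are linearly independent. This condition on the points defines an
	open subset of the $j$-fold fiber product $X \times_Y \ldots \times_Y X$. It
	is non-empty if and only if the $\xi_i$ are linearly independent over $K$, and
	its image in $Y$ is open, as $\pi$ is smooth. Hence $\dim E_y \leq \rho$ for
	all $y$, with equality on a $G$-stable dense open subset. We replace $Y$ by
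	this subset.

	Let $\xi_1, \ldots, \xi_\rho \in \fn$ restrict to a basis of $E_y$, and write
	$\xi \in \fn$ as $\sum_i f_i \xi_i$ with $f_i \in K$. By \name{Cramer}'s rule,
	the $f_i$ are regular at a point of the $\rho$-fold fiber product that lies
	over $y$. By flatness they are regular at $y$. So the $E_y$ form a vector
	bundle $E$ on $Y$, generated by the regular sections $\xi \in \fn$. The rule
	$g \cdot (\xi|_{X_y}) = (g_* \xi)|_{X_{gy}}$ makes $E$ an equivariant bundle,
	since the action of $G$ on $\fn$ is regular.

	If $\xi_a \in \fn$, then every $y \in Y$ is a zero of $a$, and
	$a_y = - \ad (\xi_a|_{X_y})$ on $E_y$. By Proposition~\ref{C.prop}, the
	regular function $\kappa(\xi_a, \xi_a) \colon y \mapsto \tr(a_y^2)$ takes only
	finitely many values. It is therefore constant, and (\ref{killing.eq}) follows
	by polarization.

	Let $\fr := \{ \xi \in \fn \mid \kappa(\xi, \fe) = 0 \}$. This subspace is
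	$G$-stable. By (\ref{killing.eq}) it is the kernel of a linear map
	$\fn \to k^\rho$, so it has finite codimension in $\fn$. It lies in the kernel
	of the Killing form of $\fe$, which is solvable by \name{Cartan}'s criterion.
	The derived series of $\fr$ now completes the chain.
\end{proof}

\subsection{Nestedness via the Lie algebra}
\label{nested.sec}

The next proposition involves no smoothness assumption on $G$. For solvable groups
acting on quasi-affine varieties, its conclusion is a theorem of \name{Cantat},
\name{Kraft}, \name{Regeta} and \name{van Santen} \cite{CKRS26}.

\begin{prop}
	\label{nested.prop}
	Let $G$ be a connected ind-group acting faithfully on a smooth variety $X$. If
	$\fg_X$ has a chain (\ref{chain.eq}) of $G$-stable ideals with abelian or
	finite-dimensional quotients, then $G$ is nested.
\end{prop}

We pass from the Lie algebra to the group by logarithmic derivatives, as in
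\cite{Pe26} and \cite{PZ26}. Let $\varphi \colon Z \to G$ be a morphism from a
smooth variety. For $t \in T_zZ$, let $a \in T_eG$ be the image of $t$ under the
differential of $z' \mapsto \varphi(z') \varphi(z)^{-1}$, and put
$\omega_\varphi(t) := \xi_a$. Then $\omega_\varphi$ is a regular $1$-form on $Z$
with values in a finite-dimensional subspace of $\fg_X$. For $\xi \in \fg_X$ and
$x \in X$, the chain rule gives
\begin{equation}
	\label{logder.eq}
	\begin{aligned}
		\omega_{\varphi \psi} &= \omega_\varphi + \varphi_* \omega_\psi \, , &
		\qquad d(\varphi \cdot x) &= \omega_\varphi |_{\varphi \cdot x} \, , \\
		d(\varphi_* \xi) &= -[\omega_\varphi, \varphi_* \xi] \, , &
		d(\varphi_*^{-1} \xi) &= \varphi_*^{-1} [\omega_\varphi, \xi] \, .
	\end{aligned}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{nested.prop}]
	Every $G_n$ lies in a closed irreducible subvariety $V \subseteq G$ with
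	$e \in V = V^{-1}$. It suffices to show that the dimensions of the products
	$V^m = V \cdots V$ are bounded. For then the increasing sequence of
	irreducible varieties $\ov{V^m}$ becomes stationary, and its last member is an
	algebraic subgroup containing $V$.

	Let $\varphi \colon Z \to V$ be a resolution of singularities. Let
	$\fh \subseteq \fg_X$ be the Lie algebra generated by the values of
	$\omega_\varphi$. It is finitely generated.

	First we show that $\fh$ is stable under $V$. Consider the functions
	$\lambda(\varphi_*^{-1} \xi)$ on $Z$, where $\xi \in \fh$ and $\lambda$ is a
	linear form on $\fg_X$ that vanishes on $\fh$. By (\ref{logder.eq}), the ideal
	sheaf they generate is stable under all local vector fields. It vanishes at a
	point over $e$, so it is zero. This gives the stability. Let
	$\varphi_m \colon Z^m \to G$ be the product map, whose image is $V^m$. By
	(\ref{logder.eq}) again,
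	\begin{equation}
		\label{values.eq}
		\textrm{$\omega_{\varphi_m}$ takes its values in $\fh$ for all $m$.}
	\end{equation}

	Next we show by induction on $i$ that $\fh_i := \fh / (\fh \cap \fa_i)$ is
	finite-dimensional. The step from $i$ to $i+1$ is clear if
	$Q := \fa_i / \fa_{i+1}$ is finite-dimensional. So let $Q$ be abelian. Then
	$\fh$ acts on $Q$ through $\fh_i$. Let $q \in Q$. By (\ref{logder.eq}) and
	(\ref{values.eq}), the differential of $z \mapsto \varphi_m(z)_* q$ has
	everywhere rank at most $\dim \fh_i$. The irreducible varieties
	$\ov{V^m q} \subseteq Q$ thus have bounded dimension, and their sequence
	becomes stationary. So $q$ lies in a finite-dimensional $V$-stable subspace of
	$Q$. By (\ref{logder.eq}) this subspace is stable under the values of
	$\omega_\varphi$, hence under $\fh$.

	It follows that every finitely generated $\fh$-submodule of $Q$ is
	finite-dimensional. Now $\fh$ is finitely generated and the finite-dimensional
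	algebra $\fh_i$ is finitely presented. So $\fh \cap \fa_i$ is finitely
	generated as an ideal of $\fh$. Its image in $Q$ is therefore
	finite-dimensional, and so is $\fh_{i+1}$. For $i = s$ we get
	$\dim \fh < \infty$.

	Finally, fix $m$. As the action is faithful and $\ov{V^m} \times \ov{V^m}$ is
	Noetherian, there are $x_1, \ldots, x_l \in X$ such that
	$g \mapsto (g x_1, \ldots, g x_l)$ is injective on $\ov{V^m}$. By
	(\ref{logder.eq}) and (\ref{values.eq}), the composite of this map with
	$\varphi_m$ has a differential of rank at most $\dim \fh$. Hence
	$\dim \ov{V^m} \leq \dim \fh$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A.thm}]
	Only iv) $\Rightarrow$ i) remains. The group $G$ acts faithfully on the smooth
	locus of the given variety. Apply Propositions~\ref{chain.prop}
	and~\ref{nested.prop} to this action.
\end{proof}

\begin{rem}
	Let $X$ be affine, let $G$ be connected and ind-regular at $e$, and let
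	$G \to \Aut(X)$ be any homomorphism of ind-groups. The last paragraph of the
	proof of Proposition~\ref{nested.prop} applies to the images of the $V^m$ in
	$\Aut(X)$. So the image of $G$ is a union of algebraic subgroups. In
	particular, for $n \geq 2$ the group $\Aut(\AA^n)$ is not even a homomorphic
	image of a connected ind-group with a smooth filtration.
\end{rem}

\begin{exa}
	\label{current.exa}
	Let $H \subseteq \GL_r$ be a connected non-solvable algebraic group and let
	$X$ be an affine variety of positive dimension. The ind-group $H(\OO(X))$ acts
	faithfully on $X \times H$. Choose a non-trivial homomorphism $\SL_2 \to H$
	and a function $f \in \OO(X)$ that is transcendental over $k$. The image $g$
	of $\left( \begin{smallmatrix} f & -1 \\ 1 & 0 \end{smallmatrix} \right)$ lies
	in the neutral component of $H(\OO(X))$. The traces of the $g^m$ are
	polynomials in $f$ of unbounded degree, so $g$ lies in no algebraic subgroup.
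	Hence $H(\OO(X))$ is not ind-regular at $e$. For $X = \AA^1$ and $k = \CC$ we
	recover the result of \cite{FGT08} quoted in the introduction.
\end{exa}

\subsection{Non-normality via the Jacobian matrix}
\label{normal.sec}

Recall that in characteristic zero a $k$-valued function on a seminormal variety
is regular as soon as its pull-back to a resolution of singularities is regular,
and that the seminormal locus is open. If infinitely many members of a filtration
of $\Aut(\AA^n)$ were seminormal at $e$, the function $\Theta$ below would thus be
regular at $e$ on every member. So the following proposition implies
Theorem~\ref{D.thm}.

\begin{prop}
	\label{theta.prop}
	Let $n \geq 2$ and $G = \Aut(\AA^n)$. There is a function
	$\Theta \colon G \to k$ such that
	\begin{itemize}
		\item[i)] $\Theta \circ \varphi$ is regular for every morphism $\varphi$
		from a smooth variety to $G$,
		\item[ii)] $\Theta|_{G_m}$ is not regular at $e$ for large $m$.
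	\end{itemize}
\end{prop}

For a smooth $k$-algebra $R$ put $P := R[x_1, \ldots, x_n]$. Let $\GL(P)$,
$\mathrm E(P)$ and $\St(P)$ be the stable general linear, elementary and Steinberg
groups. As $R$ is regular, $K_i(R) \to K_i(P)$ is bijective for $i = 1, 2$
(Theorem~V.6.3 in \cite{We13}). For $i = 1$ this shows that every $A \in \GL(P)$
with $A(0) = 1$ lies in $\mathrm E(P)$. We use the \name{Polyakov}-\name{Wiegmann}
cocycle
\[
	w(A, B) := \tr ( A^{-1} dA \wedge dB \, B^{-1} ) \in \Omega^2_{P/R} \, .
\]
The Leibniz rule gives $w(A,B) + w(AB, C) = w(A, BC) + w(B,C)$. The relation
between such central extensions and $K_2$ is classical; cf. \cite{Bl81}.

\begin{lem}
	\label{split.lem}
	There is a map $\theta \colon \mathrm E(P) \to \Omega^2_{P/R}$ with
	\[
		\theta(AB) = \theta(A) + \theta(B) + w(A,B)
	\]
	that vanishes on $\mathrm E(R)$ and on all elementary matrices $e_{ij}(f)$. It
	commutes with homomorphisms of smooth algebras $R \to R'$ and with polynomial
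	substitutions of the variables.
\end{lem}

\begin{proof}
	The rule $(\eta, A)(\eta', B) = (\eta + \eta' + w(A,B), AB)$ defines a group
	structure on $\Omega^2_{P/R} \times \mathrm E(P)$. The cocycle $w$ vanishes on
	pairs of matrices that are unitriangular for a common ordering of the indices.
	Each Steinberg relation involves only such matrices. So
	$x_{ij}(f) \mapsto (0, e_{ij}(f))$ defines a homomorphism from $\St(P)$ to
	this group.

	As $w$ vanishes on $\mathrm E(R)$, the image of $\St(R)$ lies in
	$0 \times \mathrm E(R)$. Since $K_2(P)$ is the image of $K_2(R)$, the
	homomorphism factors through $\mathrm E(P)$. Let $\theta$ be its first
	component. The compatibilities hold on the generators $x_{ij}(f)$, hence
	everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{theta.prop}]
	Let $Jg$ be the Jacobian matrix of $g \in G$. We define $\Theta(g)$ as the
	value at the origin of the coefficient of $dx_1 \wedge dx_2$ in
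	$\theta( Jg \cdot Jg(0)^{-1} )$. Property i) follows from
	Lemma~\ref{split.lem}, applied to the coordinate ring $R$ of a smooth affine
	parameter space and to its points $R \to k$.

	Suppose that ii) fails. Then $\Theta$ is regular at $e$ on every $G_m$, so it
	has a linear differential $d\Theta \colon T_eG \to k$. We identify $T_eG$ with
	a space of vector fields on $\AA^n$ (see \cite{FK18}). For
	$f \in k[x_1, x_2]$ put
	$v_f := (\partial_1 f) \partial_2 - (\partial_2 f) \partial_1$.

	Let $\ell \neq 0$ be a linear form in $x_1, x_2$ and let $j \geq 3$. The flow
	of $v_{\ell^j}$ consists of the shears
	$x \mapsto x + s j \ell(x)^{j-1} v_\ell$. Their Jacobian matrices are
	conjugate to elementary matrices under $\mathrm E(k)$. Such a conjugation does
	not change $\theta$, because $w(A,B) = 0$ if $A$ or $B$ is constant. So
	$\Theta$ vanishes on these shears, and $d\Theta(v_{\ell^j}) = 0$. The powers
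	$\ell^j$ span the forms of degree $j$. Hence
	\begin{equation}
		\label{vanish.eq}
		d\Theta(v_f) = 0 \quad
		\textrm{for all $f \in (x_1, x_2)^3 \subseteq k[x_1,x_2]$} \, .
	\end{equation}

	If $g, h \in G$ fix the origin and $Jg(0) = Jh(0) = 1$, then the chain rule
	and Lemma~\ref{split.lem} give
	\[
		\Theta(gh) = \Theta(g) + \Theta(h) + \langle g, h \rangle \, ,
	\]
	where $\langle g, h \rangle$ is the coefficient of $dx_1 \wedge dx_2$ in
	$\tr(dJg \wedge dJh)$ at the origin. Take
	\[
		g := (x_1 + x_2^2, x_2, \ldots, x_n) \, , \qquad
		h_s := (x_1, x_2 + s x_1^2, x_3, \ldots, x_n) \, .
	\]
	The function $\Theta$ vanishes on $g^{\pm 1}$ and $h_s$. In terms of matrix
	units, $dJ(g^{\pm 1}) = \pm 2 E_{12} \, dx_2$ and
	$dJh_s = 2 s E_{21} \, dx_1$. Thus
	\[
		\Theta(g^{-1} h_s g)
		= \langle h_s, g \rangle + \langle g^{-1}, h_s g \rangle = 4s + 4s = 8s \, .
	\]
	The curve $s \mapsto g^{-1} h_s g$ passes through $e$ at $s = 0$ with tangent
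	vector $v_f$, where $f = (x_1 + x_2^2)^3 / 3$. So $d\Theta(v_f) = 8$, which
	contradicts (\ref{vanish.eq}).
\end{proof}

\end{document}
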